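# On instantons and the Coulomb phase of compact abelian lattice gauge theories

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Polyakov's instanton criterion for all translation-invariant compact U(1) lattice gauge theories of finite range, with an arbitrary Gauss law, in every dimension, and with either the Wilson or the Villain action. A theory without instantons has a Coulomb phase at weak coupling, and a theory with an instanton has no Coulomb phase at any coupling. This establishes, in the Euclidean setting, the predicted massless phases of symmetric tensor (fracton) gauge theories of every rank in four dimensions. It also rules out a Coulomb phase for the U(1) Haah code and for the hollow tensor theory.

## 1. Introduction

The idea that compactness of the gauge group can destroy the photon is due to Polyakov [Po]. He observed that the monopoles of three-dimensional U(1) gauge theory are point events of finite action, or instantons, and argued that they screen the field at every coupling. In four dimensions monopoles form closed loops, which stay small at weak coupling, and the photon should survive. Both predictions are now theorems. The first was proved for the Villain action by Göpfert and Mack [GM], and the area law for the Wilson action was recently obtained by Tomar [To]. The second is due to Guth [Gu] and Fröhlich and Spencer [FS2], see also King [Ki].

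A much larger family of gauge theories has since appeared in the study of spin liquids and fractons. In these models the divergence in the Gauss law is replaced by another difference operator. Xu [Xu], Rasmussen, You and Xu [RYX], and Pretko [Pr] predicted that compact theories of symmetric tensors have gapless phases in 3+1 dimensions. For a closely related model Xu and Wu [XW] predicted the opposite, and simulations support this [Ho]. Bulmash and Barkeshli [BB] constructed U(1) theories for general Gauss laws, and left open the general study of the instantons that decide the stability of their compact versions. We are not aware of a proof, in either direction, for any of these higher-rank models.

Here we solve this problem for Euclidean lattice theories. Instantons are defined algebraically, in terms of the action alone. We show that **a gauge theory has a Coulomb phase if and only if it has no instantons** (Theorem 2.2). No reflection symmetry, ellipticity or scaling assumption is needed. Without instantons, the covariance of the dual currents agrees with that of the noncompact theory up to a factor $1-O(1/\beta)$, uniformly in the momentum.

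We use no cluster expansion or renormalisation. Duality expresses the correlations of the field through an integer-valued current, and we bound the covariance of this current from each side by constructing an estimator for independent noise. The idea of deducing order in a pure model from an estimation problem appears in Garban and Spencer [GSp], building on [AMMSS, MMP]. See also Garban and Sepúlveda [GSe]. The language of modules follows Haah [Ha].

Our results concern the two-point function of the field with free boundary conditions. We do not treat Wilson loops or the Hamiltonian limit, and we do not prove exponential decay in the screened case.

The sections contain the following.

- Section 2 introduces the models and their instantons, and states the criterion.
- Section 3 proves the existence of a Coulomb phase in the absence of instantons.
- Section 4 shows that a sufficiently integrable instanton causes screening at every coupling.
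- Section 5 shows that a gauge theory with an instanton always has such an integrable one. It then applies the criterion to the models above.
- Appendices A and B supply correlation inequalities and a bound on polynomial division.

## 2. The models and their duals

### 2.1. Local operators

Let $R=\mathbb Z[X_1^{\pm1},\dots,X_d^{\pm1}]$ and $R_{\mathbb Q}=R\otimes\mathbb Q$. We identify $R^m$ with the finitely supported integer functions on $\mathbb Z^d\times\{1,\dots,m\}$, so that $X^z$ acts as the translation $\tau_z$. We write $(\cdot,\cdot)$ and $\|\cdot\|$ for the $\ell^2$ product and norm, and $\hat u(k)=\sum_z u(z)e^{-ik\cdot z}\in\mathbb C^m$. Integrals over tori use the Haar probability measure.

A *local operator* is a matrix over $R$. It also acts on real and circle-valued functions of arbitrary support. Its transpose for $(\cdot,\cdot)$ is denoted by a star.

Fix a local operator $D$ from functions on the *links* $\mathbb Z^d\times\{1,\dots,m_1\}$ to functions on the *plaquettes* $\mathbb Z^d\times\{1,\dots,m_2\}$.

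**Definition 1.** We call $D$ a *gauge theory* if there is a local operator $G$ for which
$$R_{\mathbb Q}^{m_2}\xrightarrow{D^*}R_{\mathbb Q}^{m_1}\xrightarrow{G^*}R_{\mathbb Q}^{m_0}$$
is exact. The cokernel $\mathcal Q$ of the second map is the *charge module*.

This says that the plaquette variables $(D\theta)_p$ generate the local linear observables invariant under $\theta\mapsto\theta+G\alpha$. Since $R$ is Noetherian, every $G$ admits such a $D$.

**Example 1.** Single out a time direction with difference operator $\partial_t$. Let $G_0$ be any local operator in the remaining variables, so that $G_0^*$ is the Gauss law. Choose $B_0$ with $\operatorname{im}B_0^*=\ker G_0^*$ over $\mathbb Q$. For $\theta=(A_t,A)$, put
$$G\alpha=(\partial_t\alpha,\,G_0\alpha),\qquad D\theta=(\partial_tA-G_0A_t,\;B_0A).$$
The components of $D\theta$ are the electric and magnetic fields. These are lattice versions of the theories of [BB].

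To check exactness, let $\partial_t^*j_t+G_0^*j=0$, and write $j=\partial_t^*e+j'$ with $j'$ supported at time zero. Summing over time gives $G_0^*j'=0$, so $j'=B_0^*b$. Then $j_t=-G_0^*e$, and hence $(j_t,j)=D^*(e,b)$. Here $\mathcal Q$ is the cokernel of $G_0^*$, with time translations acting trivially.

The elements of $\mathcal C=\{n\in R^{m_2}:D^*n=0\}$ are called *currents*. Their finite real linear combinations are *real currents*. Let $\Pi(k)$ be the orthogonal projection onto $\ker\hat D(k)^*$.

Call $k$ *regular* if $\hat D(k)$ has maximal rank. Almost every $k$ is regular. For such $k$, Cramer's rule gives currents $n_1,\dots,n_r$ and a minor $\Delta\in R$ such that
$$\hat\Delta(k)\ne0,\qquad \Delta\,\mathcal C\subset\sum_iRn_i,\qquad (\hat n_i(k))_i\text{ is a basis of }\ker\hat D(k)^*.\tag{2.1}$$
In particular, a function in $\ell^2$ orthogonal to all currents is annihilated by the Fourier multiplier $\Pi$. Thus real currents are dense in the range of $\Pi$.

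### 2.2. Fields and currents

Let $\beta>0$. Let $w=e^{-\mathcal U}$ be the probability density on the circle proportional to
$$e^{\beta\cos\theta}\quad\text{(Wilson)}\qquad\text{or}\qquad\sum_{j\in\mathbb Z}e^{-\beta(\theta+2\pi j)^2/2}\quad\text{(Villain)}.$$
Its Fourier coefficients $\hat w(j)$ are $I_j(\beta)/I_0(\beta)$ and $e^{-j^2/2\beta}$ respectively. In both cases $\mathcal U''\le\beta$.

For a finite set $\Lambda$ of plaquettes, let $\mathcal C_\Lambda$ be the currents supported in $\Lambda$. Define probability measures on link angles and on $\mathcal C_\Lambda$ by
$$\mu_\Lambda(d\theta)\propto\prod_{p\in\Lambda}w((D\theta)_p)\,d\theta,\qquad \nu_\Lambda(n)\propto\prod_{p\in\Lambda}\hat w(n_p).$$
Fourier expansion gives the duality
$$Z_\Lambda(x):=\int\prod_{p\in\Lambda}w((D\theta)_p+x_p)\,d\theta=Z_\Lambda(0)\,\nu_\Lambda[e^{i(n,x)}].$$
Differentiating twice at zero, we find for $u\in\mathbb R^\Lambda$ that
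$$\nu_\Lambda[(n,u)^2]+\mu_\Lambda[(\mathcal U'(D\theta),u)^2]=\sum_{p\in\Lambda}\mu_\Lambda[\mathcal U''((D\theta)_p)]\,u_p^2.\tag{2.2}$$
This is the covariance duality of van Engelenburg and Lis [vEL], stated there for graphs. It also holds with plaquette-dependent couplings.

For $t\in(0,\infty)^\Lambda$ and $y\in\mathbb R^\Lambda$, let $\nu_{t,y}$ be the probability measure on $\mathcal C_\Lambda$ proportional to $\exp(-\frac12\sum_pt_p(n_p+y_p)^2)$. Write $\nu_t=\nu_{t,0}$.

**Lemma 2.1.** *For every real $u$ the following hold.*

1. *$-\partial_u^2\log Z_\Lambda(x)\le\nu_\Lambda[(n,u)^2]$ for all $x$.*
2. *$\nu_\Lambda[(n,u)^2]$ is nondecreasing in $\Lambda$.*
3. *The variance of $(n,u)$ under $\nu_{t,y}$ is smallest at $y=0$. Moreover, $\nu_t[(n,u)^2]$ is nonincreasing in each $t_p$.*

These inequalities follow from the method of Ginibre [Gi, MMP]. For graphs, monotonicity as in part 2 was shown in [vEL]. Part 3 is due to Regev and Stephens-Davidowitz [RS]. Proofs are given in Appendix A.

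By (2.2) and part 2, the covariance of $\nu_\Lambda$ increases to a bounded translation-invariant operator $S=S_\beta$. Its multiplier satisfies
$$0\le S(k)\le\beta\,\Pi(k).\tag{2.3}$$
Inequalities between multipliers are understood as inequalities of Hermitian matrices for almost every $k$. For the noncompact Gaussian theory, the analogue of (2.2) holds with $S=\beta\Pi$.

**Definition 2.** The model is in the *Coulomb phase* at $\beta$ if $S_\beta\ge c\,\Pi$ for some $c>0$.

**Remark 1.** By (2.2), the correlation of the field $\mathcal U'(D\theta)$ at distinct plaquettes $p,p'$ converges to $-S_{pp'}$. In the Coulomb phase the spectrum of $S(k)$ lies in $\{0\}\cup[c,\beta]$, so $\Pi(k)$ is a fixed continuous function of $S(k)$. Suppose that $\Pi$ has no continuous version. Then $S$ has none either, so the field correlations are not absolutely summable. The phase is then massless.

### 2.3. Instantons

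A *defect* is an $R$-linear map $\phi:\mathcal C\to R$. One should think of $\phi(n)(z)$ as the number of times the current $n$ encloses a copy of the defect placed at $z$.

By (2.1), for each regular $k$ there is a unique $v_\phi(k)\in\ker\hat D(k)^*$ such that
$$\widehat{\phi(n)}(k)=v_\phi(k)^*\,\hat n(k)\qquad\text{for all }n\in\mathcal C.\tag{2.4}$$
We call $v_\phi$ the *field* of the defect, and $\int|v_\phi|^2$ its *action*. Note that $v_\phi(-k)=\overline{v_\phi(k)}$, and that $|v_{r\phi}|=|\hat r|\,|v_\phi|$ for $r\in R$. If $\phi$ extends to an $R$-linear map on $R^{m_2}$, then $v_\phi$ is the projection of a trigonometric polynomial, and so it is bounded.

**Definition 3.** An *instanton* is a defect with unbounded field.

The defects form a finitely generated module. Absence of instantons therefore amounts to the boundedness of finitely many rational functions.

**Example 2.** In ordinary gauge theory on $\mathbb Z^3$, each current is uniquely an integer combination of boundaries of cubes. The map recording the coefficients is a defect with $|v_\phi(k)|^{-2}=\sum_i(2-2\cos k_i)$. This is Polyakov's monopole.

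**Theorem 2.2 (Instanton criterion).** *For every gauge theory $D$, with the Wilson or the Villain action, the following are equivalent.*

1. *The model is in the Coulomb phase for some $\beta$.*
2. *There are no instantons.*
3. *There is $C<\infty$ such that $(\beta-C)\Pi\le S_\beta\le\beta\Pi$ for all $\beta$.*

The next two sections apply to any local operator $D$. The gauge structure is used only in Section 5.

## 3. Absence of instantons implies a Coulomb phase

In this section we assume that there are no instantons. The positive constants $c,C$ depend only on $D$.

### 3.1. An estimation problem

Let $x_p\in(-\pi,\pi]$ be independent with density $w$. Let $T$ be a bounded measurable function of finitely many variables $(n,x)\bmod 2\pi$ with $n\in\mathcal C_\Lambda$. Then $T$ is invariant under $x\mapsto x+D\theta$. Averaging over $\theta$ gives
$$\mathbb E[T\,(\mathcal U'(x),u)]=-\int T\,\partial_uZ_\Lambda\,dx$$
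for $u\in\mathbb R^\Lambda$. For the same reason, the law of $T$ is unchanged if $x$ is sampled from the density $Z_\Lambda$.

The derivatives of $Z_\Lambda$ integrate to zero. Hence, by part 1 of Lemma 2.1,
$$\int\frac{(\partial_uZ_\Lambda)^2}{Z_\Lambda}=-\int Z_\Lambda\,\partial_u^2\log Z_\Lambda\le(u,Su).$$
The Cauchy–Schwarz inequality now yields the Cramér–Rao bound
$$\mathbb E[T\,(\mathcal U'(x),u)]^2\le\operatorname{Var}(T)\,(u,Su).\tag{3.1}$$
For a real current $h$, we will construct such a $T$ that is very close to $(h,x)$.

### 3.2. Setup

Choose generators $c_1,\dots,c_{m_3}$ of $\mathcal C$. For a *cell* $\gamma=(z,i)\in\mathbb Z^d\times\{1,\dots,m_3\}$, put $c_\gamma=\tau_zc_i$.

Choose also finitely many generators of the module of relations $\{r\in R^{m_3}:\sum_\gamma r_\gamma c_\gamma=0\}$, and call their translates *checks*. A finitely supported function on cells is *closed* if it is orthogonal to every check.

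Let $N_p$ be the set of cells $\gamma$ with $c_\gamma(p)\ne0$. Declare two cells adjacent if their base points are within a fixed distance. We take this distance so large that each $N_p$ and the support of each check are cliques.

**Lemma 3.1.** *Let $h=\sum_\gamma a_\gamma c_\gamma$ with $a$ real and finitely supported. If $g\ne0$ is integer-valued, closed, and has connected support, then*
$$\sum_{z\in\mathbb Z^d}(a,\tau_zg)^2\le C^{\|g\|_1}\|h\|^2.$$

*Proof.* The support of $g$ has diameter at most $C\|g\|_1$. By Lemma B.1, there are closed integer functions $g_1,\dots,g_l$, independent of $g$, such that
$$g=\sum_ir_ig_i,\qquad r_i\in R_{\mathbb Q},\qquad\sum_i\|r_i\|_1\le C^{\|g\|_1}.$$
Since $g_i$ is orthogonal to all relations, the formula
$$\phi_i\Big(\sum_\gamma a'_\gamma c_\gamma\Big)(z)=(a',\tau_zg_i),\qquad a'\in R^{m_3},$$
defines a defect. Its field is bounded by assumption. By linearity, (2.4) and Parseval's identity, $\sum_z(a,\tau_zg_i)^2\le C\|h\|^2$. The triangle inequality in $\ell^2(\mathbb Z^d)$ concludes the proof. ∎

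### 3.3. The estimator

We use minimum-weight decoding. The cluster bound in Step 2 is the one familiar from error correction [DKLP, KP].

**Proposition 3.2.** *For all large enough $\beta$ the following holds. For every real current $h$ there is a bounded measurable function $T$ of finitely many variables $(c_\gamma,x)\bmod2\pi$ such that*
$$\operatorname{Var}\big(T-(h,x)\big)\le e^{-c\beta}\|h\|^2.$$

*Proof.* Let $h=\sum a_\gamma c_\gamma\ne0$. Let $V$ be a large finite box of cells containing the support of $a$. For $\gamma\in V$ write
$$(c_\gamma,x)=\sigma_\gamma+2\pi q_\gamma,\qquad\sigma_\gamma\in(-\pi,\pi],\quad q_\gamma\in\mathbb Z.$$
Put $K=\max_i\|c_i\|_1$, and call a plaquette *bad* if $|x_p|\ge\pi/K$. This has probability $\varepsilon\le e^{-c\beta}$. We have $|q_\gamma|\le K$, and $q_\gamma=0$ unless the support of $c_\gamma$ contains a bad plaquette.

Say that $g\in\mathbb Z^V$ is *closed in $V$* if it is orthogonal to all checks supported in $V$. Supports of checks are cliques. Therefore this property survives restriction of $g$ to a connected component of any set containing its support.

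Among all $q'\in\mathbb Z^V$ with $q-q'$ closed in $V$, choose the one whose cost $(\|q'\|_1,q')\in\mathbb Z\times\mathbb Z^V$ is lexicographically smallest. The minimiser is unique. It is a function of $\sigma$, because $2\pi(r,q)=-(r,\sigma)$ for every check $r$ supported in $V$. Set $e=q-q'$ and
$$T=(a,\sigma+2\pi q')=(h,x)-2\pi(a,e).$$
To bound the variance of $(a,e)$, resample a single variable $x_p$. Mark the resulting objects with a tilde, and put $g=e-\tilde e$. This function is closed in $V$.

*Step 1: if $g\neq0$, its support is connected and meets $N_p$.* Suppose that a component $A$ of the support misses $N_p$. On $A$ we have $q=\tilde q$, and so $g=\tilde q'-q'$ there. Since $g1_A$ is closed in $V$, exchanging the values of $q'$ and $\tilde q'$ on $A$ produces competitors in the two minimisation problems. Both differ from the minimisers, yet the sum of the two costs is unchanged. This is impossible. Thus every component meets the clique $N_p$, and there is only one.

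*Step 2: $\|g\|_1$ has an exponential tail.* Let $A$ now be the component of $\operatorname{supp}e\cup\operatorname{supp}\tilde e$ containing the support of $g$. Comparing $q'$ with the competitor $q'+e1_A$ gives $\|q'1_A\|_1\le\|q1_A\|_1$. The same holds with tildes. Therefore
$$N:=\|e1_A\|_1+\|\tilde e1_A\|_1\le2\|q1_A\|_1+2\|\tilde q1_A\|_1.$$
Also $N\ge|A|$ and $N\ge\|g\|_1$.

The currents $c_\gamma$ with $\gamma\in A$ cover at most $KN$ plaquettes. By the last display, at least $cN$ of them are bad for $x$ or for $\tilde x$. There are at most $C^j$ connected sets of size at most $j$ meeting $N_p$. A union bound gives
$$\mathbb P(g\ne0,\,N=j)\le C^j(2\varepsilon)^{cj}.$$
So for large $\beta$ and each fixed $g_0\ne0$ we have $\mathbb P(g=g_0)\le e^{-c\beta\|g_0\|_1}$.

*Step 3: summation.* The support of $g_0$ meets $N_p$ for at most $C\|g_0\|_1$ plaquettes $p$. By the Efron–Stein inequality,
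$$\operatorname{Var}(a,e)\le C\sum_{g_0}\|g_0\|_1\,e^{-c\beta\|g_0\|_1}(a,g_0)^2.\tag{3.2}$$
The sum runs over nonzero $g_0$ that are closed in $V$ and have connected support. Up to translation, there are at most $C^j$ integer functions with connected support and $\ell^1$ norm $j$. By Lemma 3.1, the closed $g_0$ therefore contribute at most
$$\sum_{j\ge1}C^je^{-c\beta j}\|h\|^2.$$

If $g_0$ is not closed and $(a,g_0)\ne0$, its support joins that of $a$ to a cell adjacent to the complement of $V$. Then $\|g_0\|_1\ge j_V$, where $j_V\to\infty$ as $V$ grows. These terms contribute at most $\|a\|_1^2\sum_{j\ge j_V}C^je^{-c\beta j}$. For large $\beta$ this tends to zero, so it suffices to take $V$ large. ∎

### 3.4. The lower bound

**Theorem 3.3.** *If $D$ has no instantons, then $S_\beta\ge(\beta-C)\Pi$ for all $\beta$.*

*Proof.* We may assume that $\beta$ is large. Integration by parts and Laplace's method give
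$$\mathbb E[x_p\,\mathcal U'(x_p)]=1-w(\pi)\ge1-e^{-c\beta},\qquad\mathbb E[x_p^2]=\beta^{-1}+O(\beta^{-2}).$$
Moreover, $\mathcal U'(x_p)$ is centred, with variance $\mathbb E[\mathcal U''(x_p)]\le\beta$.

Let $h\neq0$ be a real current and take $T$ from Proposition 3.2. Then
$$\mathbb E[T\,(\mathcal U'(x),h)]\ge(1-Ce^{-c\beta})\|h\|^2,\qquad\operatorname{Var}(T)\le(\beta^{-1}+C\beta^{-2})\|h\|^2.$$
Apply (3.1) with $u=h$ and $\Lambda$ large to obtain $(h,Sh)\ge(\beta-C)\|h\|^2$. The theorem follows since real currents are dense in the range of $\Pi$. ∎

## 4. Instantons imply screening at every coupling

Constants in this section may depend on $\beta$ and on the defect, but not on $\Lambda$.

**Theorem 4.1 (Screening).** *Let $\phi$ be a defect with $v_\phi\in L^\kappa$ for some $\kappa>2$. For every $\beta>0$ there is $C<\infty$ such that*
$$v_\phi(k)^*S_\beta(k)\,v_\phi(k)\le C\qquad\text{for almost every }k.$$
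*If $\phi$ is an instanton, the model is therefore not in the Coulomb phase at any $\beta$.*

### 4.1. Reduction to Gaussian weights

Both actions admit a representation
$$\hat w(j)=\int_0^\infty e^{-tj^2/2}\lambda(dt)$$
with a probability measure $\lambda$. For the Villain action $\lambda=\delta_{1/\beta}$. For the Wilson action, Hartman and Watson [HW] proved that there is a $\lambda$ with $\int e^{-ts^2/2}\lambda(dt)=I_s(\beta)/I_0(\beta)$ for all real $s\ge0$. The series for $I_s$ then gives
$$\lambda\{t\le1/s\}\le e^{s/2}\frac{(\beta/2)^s}{\Gamma(s+1)}.$$
Hence $1/t$ has all exponential moments. The same is true under the probability measure $\lambda'(dt)\propto t^{-1/2}\lambda(dt)$.

Let $\mathbf E$ denote expectation over independent $t_p$ with law $\lambda'$. This mixture was used for the XY model in [AHPS], and a comparison similar to the next one appears in [To].

**Lemma 4.2.** *For every real $u$, we have $\nu_\Lambda[(n,u)^2]\le\mathbf E\,\nu_t[(n,u)^2]$.*

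*Proof.* The measure $\nu_\Lambda$ is a mixture of the $\nu_t$. With respect to $\mathbf E$, the mixing density is proportional to
$$F(t)=\prod_{p\in\Lambda}\sqrt{t_p}\sum_{n\in\mathcal C_\Lambda}e^{-\frac12\sum_pt_pn_p^2}.$$
By (2.2) for the Villain action with couplings $1/t_p$,
$$2\,\partial_{t_p}\log F=1/t_p-\nu_t[n_p^2]\ge0.$$
Thus $F$ is nondecreasing, while $\nu_t[(n,u)^2]$ is nonincreasing by Lemma 2.1. The claim follows from the Harris inequality. ∎

### 4.2. A periodic approximation of the identity

We will approximate a Gaussian variable by a periodic function of itself, with an error of high Hermite rank. As in [BM], high rank makes the covariances of the errors summable.

*Proof of Theorem 4.1.* Let $f\in\ell^2$ be the real function on plaquettes with $\hat f=v_\phi$, and put $f_z=\tau_zf$. By (2.4),
$$(f_z,n)=\phi(n)(z)\in\mathbb Z\qquad\text{for all }n\in\mathcal C.\tag{4.1}$$
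The function $z\mapsto(f,f_z)$ has Fourier transform $|v_\phi|^2\in L^{\kappa/2}$. By the Hausdorff–Young inequality, it belongs to $\ell^{2M}$ for some integer $M\ge1$. Solving a Vandermonde system, choose real $b_1,\dots,b_M$ such that
$$\chi(s):=\sum_{l=1}^Mb_l\sin(2\pi ls)=s+O(s^{2M+1})\qquad\text{as }s\to0.$$

Given $t$, let $y_p$ be independent centred Gaussians of variance $1/t_p$, with expectation $\mathbb E$. For almost every $t$, the variables $Y_z=(f_z,y)$ are well defined. They are jointly Gaussian with covariance
$$\Gamma_{zz'}=\sum_pf_z(p)f_{z'}(p)/t_p.$$
Define
$$\psi_z=\sum_{l=1}^Mb_l\,e^{2\pi^2l^2\Gamma_{zz}}\sin(2\pi lY_z)-Y_z.$$

Let $\alpha$ be real and finitely supported, and let $u=\sum_z\alpha_zf_z$. Condition on the class of $y$ modulo $\mathcal C_\Lambda$. Then $y=y^0+n$, where $y^0$ is a representative of the class and $n$ has law $\nu_{t,y^0}$. By (4.1), the sine terms are constant on the class. Hence $\sum_z\alpha_z\psi_z$ equals $-(u,n)$ plus a constant. Part 3 of Lemma 2.1 gives
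$$\nu_t[(n,u)^2]\le\mathbb E\Big[\Big(\sum_z\alpha_z\psi_z\Big)^2\Big].\tag{4.2}$$

In terms of Wick powers, $e^{\omega^2\Gamma_{zz}/2}e^{i\omega Y_z}=\sum_j(i\omega)^j{:}Y_z^j{:}/j!$. Our choice of $\chi$ therefore gives
$$\psi_z=\sum_{j>2M}\frac{\chi^{(j)}(0)}{j!}\,{:}Y_z^j{:}.$$
Since $|\chi^{(j)}(0)|\le C^j$, orthogonality of Wick powers yields
$$|\mathbb E[\psi_z\psi_{z'}]|\le\sum_{j>2M}\frac{C^j|\Gamma_{zz'}|^j}{j!}\le C\,\Gamma_{zz'}^{2M}e^{C|\Gamma_{zz'}|}.\tag{4.3}$$

It remains to average over $t$. We have $|\Gamma_{zz'}|\le\sum_p(f_z(p)^2+f_{z'}(p)^2)/2t_p$. By Jensen's inequality, each exponential moment of $|\Gamma_{zz'}|$ is bounded uniformly in $z,z'$. The Marcinkiewicz–Zygmund inequality for independent sums gives
$$\big(\mathbf E\,\Gamma_{zz'}^{4M}\big)^{1/4M}\le C|(f_z,f_{z'})|+C\Big(\sum_pf_z(p)^2f_{z'}(p)^2\Big)^{1/2}.$$
As a function of $z'-z$, the first term is in $\ell^{2M}$. The second is in $\ell^2\subset\ell^{2M}$, since $\sum_{z'}\sum_pf_z(p)^2f_{z'}(p)^2\le\|f\|^4$. By (4.3) and Cauchy–Schwarz,
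$$\sup_z\sum_{z'}\mathbf E\,|\mathbb E[\psi_z\psi_{z'}]|<\infty.$$

Together with (4.2) and Lemma 4.2, this shows that $\nu_\Lambda[(n,u)^2]\le C\|\alpha\|^2$. The covariance operators are uniformly bounded, so we may let $\Lambda$ grow and obtain
$$\int|\hat\alpha|^2\,v_\phi^*Sv_\phi\,dk\le C\int|\hat\alpha|^2\,dk.$$
This extends to complex $\alpha$, because $f$ is real and $S$ is a real symmetric operator. The pointwise bound follows.

Finally, $v_\phi$ lies in the range of $\Pi$. So $S\ge c\Pi$ would force $|v_\phi|^2\le C/c$. ∎

## 5. The criterion for gauge theories

### 5.1. Instantons of finite action

For a general $D$ there is a gap between Theorems 3.3 and 4.1. The vortices of the planar Villain spin model are instantons of infinite action, and they do not screen at low temperature [FS1]. Gauge invariance closes this gap.

**Proposition 5.1.** *If a gauge theory has an instanton, then it has one whose field belongs to $L^\kappa$ for all $1\le\kappa<3$.*

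*Proof.* For an instanton $\phi$, consider the ideal
$$\mathfrak p=\{r\in R:\ r\phi\text{ has bounded field}\}.$$
Choose $\phi$ so that $\mathfrak p$ is maximal among these ideals. Then $\mathfrak p$ is prime. Indeed, if $r\notin\mathfrak p$, the ideal of the instanton $r\phi$ contains $\mathfrak p$ and hence equals it. Also, $\mathfrak p$ contains no nonzero integer, so $R_{\mathfrak p}$ is a localisation of $R_{\mathbb Q}$.

We claim that $\mathfrak p$ has height at least three. Otherwise $R_{\mathfrak p}$ is a regular local ring of global dimension at most two. By Definition 1, the localised image of $D^*$ is a second syzygy of $\mathcal Q_{\mathfrak p}$, and so it is projective. Then $\mathcal C_{\mathfrak p}$ is a direct summand of $R_{\mathfrak p}^{m_2}$. Clearing denominators, we find $r\notin\mathfrak p$ such that $r\phi$ extends to $R^{m_2}$. Its field is then bounded, which contradicts $r\notin\mathfrak p$.

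In characteristic zero, the Jacobian matrix of generators of a prime ideal, taken modulo that ideal, has rank equal to the height [Ei, §16.6]. After relabelling the coordinates, there are therefore $g_1,g_2,g_3\in\mathfrak p$ with
$$s:=\det\big(X_j\,\partial g_i/\partial X_j\big)_{i,j\le3}\notin\mathfrak p.$$
Thus $s\phi$ is an instanton. We show that its field has the required integrability.

Let $\eta=(\eta_1,\eta_2,\eta_3)$ range over the eight maps with $\eta_i\in\{\operatorname{Re}\hat g_i,\operatorname{Im}\hat g_i\}$. Let $J_\eta$ be the Jacobian determinant of $\eta$ in the variables $k_1,k_2,k_3$. Multilinearity gives $|\hat s|\le\sum_\eta|J_\eta|$. Since $g_i\in\mathfrak p$, we also have $|v_\phi|\le C/|\eta|$ for each $\eta$. As $\hat s$ is bounded,
$$\int|v_{s\phi}|^\kappa\,dk\le C\sum_\eta\int_{\{J_\eta\neq0\}}\frac{|J_\eta|}{|\eta|^\kappa}\,dk.$$

Fix $k_4,\dots,k_d$. By Bézout's theorem in the variables $\cos k_j,\sin k_j$ with $j\le3$, the number of nondegenerate solutions of $\eta=y$ is bounded uniformly in $y$ and in the fixed coordinates. The area formula then bounds each integral by
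$$C\int_{y\in\mathbb R^3,\ |y|\le C}|y|^{-\kappa}\,dy<\infty.\qquad∎$$

*Proof of Theorem 2.2.* Statement 2 implies statement 3 by Theorem 3.3 and (2.3), and statement 3 clearly implies statement 1. If statement 2 fails, Proposition 5.1 and Theorem 4.1 exclude a Coulomb phase at every $\beta$. ∎

### 5.2. The charge module

In many cases the answer can be read off from the support of $\mathcal Q$. This is the algebraic subset of $(\mathbb C\setminus\{0\})^d$ on which the matrix $G^*$ fails to be surjective.

**Corollary 5.2.** *Let $D$ be a gauge theory with charge module $\mathcal Q$.*

1. *If the support of $\mathcal Q$ has codimension at least four, the model is in the Coulomb phase for all large $\beta$.*
2. *If $\mathcal Q$ is Cohen–Macaulay of pure codimension three and its support meets the unit torus, there is no Coulomb phase at any $\beta$.*

*Proof.* We use standard facts from [Ei, Chapters 18 and 19]. By Definition 1, the cokernel of the restriction map
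$$\operatorname{Hom}(R_{\mathbb Q}^{m_2},R_{\mathbb Q})\to\operatorname{Hom}(\mathcal C\otimes\mathbb Q,R_{\mathbb Q})$$
is $\operatorname{Ext}^3(\mathcal Q,R_{\mathbb Q})$. This module vanishes when the codimension exceeds three. Then a nonzero integer multiple of each defect extends to $R^{m_2}$, and there are no instantons. This proves part 1.

In part 2, the Auslander–Buchsbaum formula shows that $\mathcal Q$ has projective dimension three at every point of its support. Hence $\mathcal C\otimes\mathbb Q$ is projective. By the dual basis lemma, $n=\sum_i\phi_i(n)c_i$ for all currents $n$, where the $c_i$ are currents and the $\phi_i$ are rational multiples of defects.

Suppose that there are no instantons. By (2.4) and continuity,
$$|\widehat{\phi_i(n)}(k)|\le C|\hat n(k)|$$
for every $k$ and every $n\in\mathcal C_{\mathbb C}:=\mathcal C\otimes\mathbb C$. Let $k_0$ be a momentum corresponding to a point of the support, with maximal ideal $\mathfrak m\subset R\otimes\mathbb C$. If $\hat n(k_0)=0$, then each $\phi_i(n)$ lies in $\mathfrak m$, so $n\in\mathfrak m\mathcal C_{\mathbb C}$.

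Thus $\mathcal C_{\mathbb C}/\mathfrak m\mathcal C_{\mathbb C}\to\mathbb C^{m_2}$ is injective. Its kernel is $\operatorname{Tor}_3(\mathcal Q\otimes\mathbb C,(R\otimes\mathbb C)/\mathfrak m)$, which is nonzero because the projective dimension at $\mathfrak m$ is three. This is a contradiction. ∎

### 5.3. Examples

All the models below have the form of Example 1. We write $k=(\omega,\mathbf k)$ for frequency and spatial momentum.

**Example 3 (Symmetric tensor theories).** Let $d\ge3$ and $1\le r\le m$. Consider the gauge transformations
$$A_{i_1\dots i_m}\mapsto A_{i_1\dots i_m}+\partial_{(i_1}\cdots\partial_{i_r}\alpha_{i_{r+1}\dots i_m)},$$
where the $\partial_i$ are spatial differences, the brackets denote symmetrisation, and denominators are cleared. These are the theories with derivative constraints of [RYX]. For $m=2$ they are the vector and scalar charge theories of [Xu, Pr].

Identify symmetric tensors with homogeneous polynomials in a variable $y$. Up to normalisation, the symbol of $G_0$ is multiplication by $(\sum_i(X_i-1)y_i)^r$. This is injective unless all $X_i=1$. So $\mathcal Q$ is supported at the single point $X=(1,\dots,1)$, and it is Cohen–Macaulay of codimension $d$. By Corollary 5.2, **each of these theories has a Coulomb phase at weak coupling if $d\ge4$, and has none at any coupling if $d=3$.**

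The Coulomb phase is massless. Indeed, $\Pi$ is continuous away from the origin, since the sequence in Definition 1 splits off the support of $\mathcal Q$. We check that it has no limit at the origin.

- At $\omega=0$, the range of $\Pi$ contains the purely electric vectors $(e,0)$ with $\hat G_0(\mathbf k)^*e=0$. Nonzero such $e$ exist by counting dimensions.
- For fixed $\omega\ne0$, every $(e,b)$ in the range satisfies $|1-e^{i\omega}|\,|e|=|\hat B_0(\mathbf k)^*b|$. Constant tensors are of the form $G_0\alpha$ with $\alpha$ a polynomial, so $\hat B_0(0)=0$. Hence the electric block of $\Pi$ tends to zero as $\mathbf k\to0$.

By Remark 1, the field correlations are not summable.

**Example 4 (Fractal Gauss laws).** Let $d=4$ and $G_0\alpha=(P_1\alpha,P_2\alpha)$, where $P_1,P_2$ are coprime Laurent polynomials with a common zero on the unit torus. Then $\mathcal Q$ is a complete intersection of codimension three, and there is no Coulomb phase.

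This covers the U(1) Haah code [BB], for which $P_1=X_1+X_2+X_3-3$ and $\hat P_2(0)=0$. Here we can say more. Take $B_0A=P_1A_2-P_2A_1$. The currents are then freely generated by a single current $c_1$, with
$$|\hat c_1|^2=|1-e^{i\omega}|^2+|\hat P_1|^2+|\hat P_2|^2\ge c(\omega^2+|\mathbf k|^4)\qquad\text{on }[-\pi,\pi]^4.$$
The defect given by $\phi(c_1)=1$ has $|v_\phi|=1/|\hat c_1|$, which lies in $L^\kappa$ for $\kappa<5/2$. Since $\Pi$ has rank one, Theorem 4.1 gives $S_\beta(k)\le C|k|^2\,\Pi(k)$ at every coupling.

In contrast, consider the model of [BB] whose Gauss law has the three coefficients $3\partial_1-\partial_3$, $3\partial_2-\partial_1$ and $3\partial_3-\partial_2$. Its charge module is supported at one point, so it has a Coulomb phase at weak coupling.

**Example 5 (The hollow theory).** Let $d=4$ and $G_0\alpha=(\partial_1\partial_2\alpha,\partial_2\partial_3\alpha,\partial_3\partial_1\alpha)$, as in [XW, Ho]. Then $\mathcal Q$ is the coordinate ring of three lines through the point $X=(1,\dots,1)$. A reduced curve is Cohen–Macaulay, so there is no Coulomb phase at any coupling.

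## Appendix A. Correlation inequalities

*Proof of Lemma 2.1.* Let $F$ be positive, smooth and even, and suppose that $F(a+b)F(a-b)$ is a positive semidefinite kernel in $(a,b)$. The Cauchy–Schwarz inequality at the points $(x\pm su)/2$ gives
$$F(x+su)F(x-su)F(0)^2\ge F(x)^2F(su)^2.$$
Expanding to second order in $s$, we get
$$\partial_u^2\log F(x)\ge\partial_u^2\log F(0).\tag{A.1}$$

The kernel $K(a,b)=w(a+b)w(a-b)$ is positive semidefinite. For the Wilson action it is proportional to $e^{2\beta\cos a\cos b}$. For the Villain action it equals
$$\sum_{i=0,1}\vartheta_i(a)\vartheta_i(b),\qquad\vartheta_i(a)=\sum_{j\in i+2\mathbb Z}e^{-j^2/4\beta}\cos(ja).$$
The map $(\theta,\theta')\mapsto(\theta+\theta',\theta-\theta')$ is a surjective endomorphism of a torus, so it preserves Haar measure. Hence
$$Z_\Lambda(a+b)Z_\Lambda(a-b)=\iint\prod_{p\in\Lambda}K\big((D\theta)_p+a_p,(D\theta')_p+b_p\big)\,d\theta\,d\theta'.$$
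This kernel is positive semidefinite by the Schur product theorem. Now (A.1) gives part 1.

Let $\Lambda'=\Lambda\cup\{p\}$ with $p\notin\Lambda$. The difference $Z_{\Lambda'}(0)Z_\Lambda(x)-Z_{\Lambda'}(x)Z_\Lambda(0)$ is the same double integral at $a=b=x/2$, with one extra factor at $p$. This factor is the kernel
$$w(A-B)-w(A+B)=2\sum_j\hat w(j)\sin(jA)\sin(jB),$$
which is again positive semidefinite. So the difference is nonnegative. The characteristic function of $\nu_\Lambda$ is therefore nonincreasing in $\Lambda$, and expanding at $x=0$ gives part 2.

For part 3, let $|y|_t^2=\sum_pt_py_p^2$ and $F(y)=\sum_{n\in\mathcal C_\Lambda}e^{-|n+y|_t^2/2}$. Group pairs $(n,n')$ by the common class of $n\pm n'$ modulo $2\mathcal C_\Lambda$. This gives
$$F(a+b)F(a-b)=\sum_{\xi\in\mathcal C_\Lambda/2\mathcal C_\Lambda}F_\xi(a)F_\xi(b),\qquad F_\xi(a)=\sum_{n\in\xi}e^{-|a+n/2|_t^2}.$$
So (A.1) applies. The derivative $\partial_u^2\log F(y)$ is the variance of $\sum_pt_pu_pn_p$ under $\nu_{t,y}$, minus $|u|_t^2$. This proves the first claim.

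Since the variance is smallest at $y=0$, its second derivative in $y_p$ is nonnegative there. This reads
$$\operatorname{Cov}_{\nu_t}\big((n,u)^2,n_p^2\big)\ge2\,\nu_t[(n,u)n_p]^2\ge0.$$
The left side equals $-2\,\partial_{t_p}\nu_t[(n,u)^2]$, which proves the second claim. ∎

## Appendix B. Division with bounds

**Lemma B.1.** *Every submodule $\mathcal M\subset R_{\mathbb Q}^m$ has integer generators $g_1,\dots,g_l$ and a constant $C$ with the following property. Each $g\in\mathcal M$ whose support has diameter at most $N$ can be written as $g=\sum_ir_ig_i$, with $r_i\in R_{\mathbb Q}$ and*
$$\sum_i\|r_i\|_1\le C^{N+1}\|g\|_1.$$

*Proof.* Give the monomial $X^z\mathbf e_j$, with $z\in\mathbb N^d$, the weight $\sum_i\zeta_iz_i+\zeta'_j$. Here the numbers $\zeta_i,\zeta_j'\in[1,2]$ are linearly independent over $\mathbb Q$. The weights define a monomial order. Let $g_1,\dots,g_l$ be a Gröbner basis of $\mathcal M\cap\mathbb Q[X]^m$ for this order [Ei, Chapter 15], scaled to have integer coefficients.

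For $L>1$, let $|g|_L$ be the sum of the absolute values of the coefficients of $g$, each multiplied by $L^{\text{weight}}$. Fix $L$ so large that, in each $g_i$, the nonleading terms together have at most half the norm of the leading term.

Translate $g$ so that its support lies in $[0,N]^d$, and run the division algorithm. It terminates with remainder zero. A step that cancels a leading term of norm $\delta$ lowers the norm of the remainder by at least $\delta/2$. The coefficient of the monomial multiplier used in that step is at most $\delta$ in absolute value. Summing over the steps gives
$$\sum_i\|r_i\|_1\le2|g|_L\le2L^{2dN+2}\|g\|_1.\qquad∎$$
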